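# Sign-rank and distal tools for graphs of linear neighborhood complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every class of graphs of linear neighborhood complexity has bounded sign-rank. That is, adjacency in such graphs is incidence between points and half-spaces in a fixed dimension. The result covers classes of bounded twin-width, merge-width or flip-width, and all small hereditary classes. No superlinear bound on neighborhood complexity is sufficient. We then show that on a class of bounded merge-width, every first-order formula, with any number of free variables, is given by the sign of a polynomial of bounded complexity. In both settings we obtain distal cell decompositions, a cutting lemma and a polynomial regularity lemma with homogeneous parts.

## 1 Introduction

A class of graphs has *linear neighborhood complexity* if, for some constant $c$, the vertices of each of its graphs have at most $c|A|$ different neighborhoods in any non-empty set $A$. This holds for classes of bounded expansion [18], bounded twin-width [5, 17], and bounded merge-width or flip-width [3]. Recently it was proven for all *small* classes, that is, hereditary classes with at most $n!\,2^{O(n)}$ labeled graphs on $n$ vertices [19].

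Przybyszewski [17] proved two theorems about graphs of bounded twin-width. They have linear neighborhood complexity, and their edge relation becomes distal once a suitable order is added. The second theorem gives them the cutting lemma and the regularity lemma known from semialgebraic geometry. Its proof depends on the absence of large mixed minors, which is specific to twin-width. We show that linear neighborhood complexity alone forces the graphs to be semialgebraic, and hence yields these tools.

**Linear neighborhood complexity implies bounded sign-rank.** The *sign-rank* of a graph is the least $D$ for which there are vectors $a_v,b_v\in\mathbb R^D$ such that $\langle a_u,b_v\rangle$ is positive when $uv$ is an edge and negative otherwise.

**Theorem** (Informal version of Theorem 6). *Every class of graphs of linear neighborhood complexity has bounded sign-rank.*

Bounded sign-rank was known for set systems of VC-dimension one [1] and for classes of structurally bounded expansion [12]. For linear neighborhood complexity, the best earlier bound we know is $O(\log n)$, which follows from orders with low crossing number [1, 4]. To our knowledge, the constant bound is new already for twin-width. Together with [19], it shows that a bound on the *number* of graphs in a hereditary class can force a geometric representation: every small class has bounded sign-rank.

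The hypothesis is tight. Replacing $c$ by any function of $|A|$ that tends to infinity makes the theorem false (Proposition 14).

**All formulas are semialgebraic in classes of bounded merge-width.** The conclusions of [17] point out that all graph formulas are distal, after adding an order, both for bounded twin-width and for bounded expansion. They suggest distality as a route to a common theory of the two notions. Merge-width, introduced by Dreier and Toruńczyk [11], generalizes both. Bonamy and Geniet [3] proved that graphs of bounded merge-width contain homogeneous pairs of linear size, which is one consequence of distality. We prove much more.

**Theorem** (Informal version of Theorem 9). *On a class of bounded merge-width, every first-order formula $\varphi(x_1,\dots,x_k)$ is the sign of a polynomial of bounded degree, evaluated at points of bounded dimension assigned to the vertices.*

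**Distal combinatorial tools.** The two theorems let us transfer results from the real field.

**Theorem** (Informal version of Theorem 13). *The edge relation on a class of linear neighborhood complexity, and every formula on a class of bounded merge-width, is distal in an expansion. It has cuttings of polynomial size, and regularity partitions of polynomial size in which almost all boxes are homogeneous.*

**Methods.** We introduce programs whose main instruction finds one of the first few elements in which two sets differ. A program of bounded length can be turned into one polynomial. This step uses Hankel determinants, as in Prony's method. It is inspired by the determinantal proof of Göös, Harms, Imbach and Sokolov [15] that $k$-Hamming distance has constant sign-rank.

To write such a program for adjacency, we build a hierarchy of partitions in which every vertex crosses a bounded number of parts on each level. The construction combines a closure rule, like those used for sparse graphs [10], with propagation between levels, as in fractional cascading [7]. We search the hierarchy using long-path decompositions [2]. For merge-width we follow logical types along a construction sequence, an idea taken from [11, 14].

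**Structure of the paper.** Section 2 fixes the notation and Section 3 develops the programs. The two main theorems are proven in Sections 4 and 5. In Section 6 we derive the distal tools and show tightness. Section 7 contains concluding remarks.

## 2 Preliminaries

### 2.1 Graph definitions and notations

Graphs are finite, simple and undirected, and $N(v)$ is the open neighborhood of $v$. A graph $G=(V,E)$ has *neighborhood complexity at most $c$* if $|\{N(v)\cap A:v\in V\}|\le c|A|$ for every non-empty $A\subseteq V$. We take $c\ge2$ to be an integer.

A vertex $u$ *crosses* $B\subseteq V$ if both $B\cap N(u)$ and $B\setminus N(u)$ are non-empty. For $S\subseteq V$, let $\mathcal P(S)$ be the partition of $V$ according to $N(v)\cap S$. Adding $u$ to $S$ splits in two exactly those parts that $u$ crosses.

### 2.2 Tree definitions and notations

Trees are rooted, and the *level* of a node is its distance from the root. Every node is its own ancestor and descendant. For a leaf $x$, we write $x_i$ for its ancestor on level $i$. A *subtree* is a non-empty set of nodes closed under taking ancestors.

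The *square* of a tree $T$ is the tree whose nodes are the pairs of nodes of $T$ lying on the same level. Parents are taken coordinatewise.

### 2.3 Definition of merge-width

A *construction sequence* of $G$ [11] maintains a partition of $V$ and a set of *resolved* pairs of distinct vertices. Initially the parts are singletons and no pair is resolved. Each step either merges two parts or *resolves* two parts $A,B$, possibly equal. In the latter case, all unresolved pairs between $A$ and $B$ become resolved, and these pairs must be all edges or all non-edges. At the end there is one part and every pair is resolved.

The *radius-$\rho$ width* of the sequence is the largest number of parts met, at any moment, by a ball of radius $\rho$ in the graph of resolved pairs. A class has *bounded merge-width* if for every $\rho$ there is $w$ such that each of its graphs has a construction sequence of radius-$\rho$ width at most $w$.

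### 2.4 Distality

Following [8, 17], a formula $\varphi(\bar x;\bar y)$ is *distal* in a class of structures if there is a finite set $\Psi$ of formulas $\psi(\bar x;\bar y_1,\dots,\bar y_n)$ with the following property. For each structure in the class and each non-empty finite set $S$ of $\bar y$-tuples, the $\bar x$-tuples are covered by sets defined by formulas of $\Psi$ with parameters in $S$. On each of these sets, every $\varphi(\bar x;\bar s)$ with $\bar s\in S$ has a constant truth value.

## 3 Difference programs

### 3.1 From programs to polynomials

**Definition 1.** Let $Z$ be a finite set of *values*, containing a special value $\bot$. A *program* of *length* $\ell$ and *range* $t$ has registers $z_1,\dots,z_\ell$. The first $k$ hold the input. Every later register is computed from earlier registers $z_a,z_b,z_c$ by one of the following instructions.

- *Lookup:* return $f(z_a)$, for a function $f:Z\to Z$.
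- *Choice:* return $z_b$ if $z_a\in Y$ and $z_c$ otherwise, for a set $Y\subseteq Z$.
- *Difference:* return the $j$-th smallest element of $X(z_a)\,\triangle\,X'(z_b)$, or $\bot$ if there is none. Here $j\le t$, the maps $X,X'$ send values to subsets of $Z\setminus\{\bot\}$, and $Z$ carries a linear order.

The program *accepts* if $z_\ell$ belongs to a prescribed subset of $Z$.

The functions, sets and orders are arbitrary and are chosen separately for each instruction. They may depend on the graph under consideration, as may $Z$. A value can be any finite object, such as a pair of nodes. However, a lookup has only one argument, so two registers cannot in general be combined into a pair.

**Lemma 2.** *Suppose that $V\subseteq Z$ and that a program of length $\ell$ and range $t\ge1$ accepts exactly the tuples of $R\subseteq V^k$ among the inputs from $V^k$. Then there are a map $p:V\to\mathbb R^d$ with $d\le(8t)^\ell$ and a polynomial $F$ of degree at most $(8t)^{\ell^2}$ such that $F(p(v_1),\dots,p(v_k))$ is positive on $R$ and negative on $V^k\setminus R$.*

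*Proof.* We eliminate the registers from the last one. At stage $s$ we have a map $\lambda:Z\to\mathbb R^d$ and a polynomial $F$ of degree at most $\delta$ such that $F(\lambda(z_1),\dots,\lambda(z_s))$ is positive on accepted inputs and negative on the others. For $s=\ell$, let $\lambda$ take the values $\pm1$ according to acceptance, and let $F$ be the last variable.

These are finitely many strict inequalities. So before eliminating $z_s$ we may perturb $\lambda$ so that none of its coordinates vanishes anywhere.

If $z_s=f(z_a)$, append $\lambda(f(z))$ to each label $\lambda(z)$. If $z_s$ is a choice, append the indicator $\beta(z)$ of $Y$, and substitute $\beta(z_a)\lambda(z_b)+(1-\beta(z_a))\lambda(z_c)$ for $\lambda(z_s)$.

Suppose that $z_s$ is a $j$-th difference. Add $j$ copies of $\bot$, each labeled $\lambda(\bot)$, at the end of the order. Put them into every set $X(z)$ and into no set $X'(z)$. Now the $j$-th difference always exists. Enumerate the resulting ordered set as $\omega_1<\omega_2<\cdots$.

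Let $g$ be a coordinate of $\lambda$ or the constant function $1$. For $\varepsilon>0$ and $0\le e\le 2j-2$ define
$$m_{g,e}(U)=\sum_{\omega_n\in U}\varepsilon^n g(\omega_n)\,n^e .$$
Append all the numbers $m_{g,e}(X(z))$ and $m_{g,e}(X'(z))$ to the label of $z$. Put $H_{g,0}=1$, and for $1\le i\le j$ put
$$H_{g,i}=\det\big[m_{g,\alpha+\beta}(X(z_a))-m_{g,\alpha+\beta}(X'(z_b))\big]_{0\le\alpha,\beta<i}.$$
This is a polynomial of degree at most $i$ in the new labels of $z_a$ and $z_b$.

Let $n_1<n_2<\cdots$ be the indices of the elements of $X(z_a)\triangle X'(z_b)$. Let $\sigma_n=1$ if $\omega_n\in X(z_a)$, and $\sigma_n=-1$ otherwise. By the Cauchy–Binet formula,
$$H_{g,i}=\sum_{\substack{J\subseteq\{n_1,n_2,\dots\}\\|J|=i}}\ \prod_{\substack{n,n'\in J\\ n<n'}}(n'-n)^2\ \prod_{n\in J}\sigma_n\varepsilon^n g(\omega_n).$$
The unique term of lowest order in $\varepsilon$ comes from $J=\{n_1,\dots,n_i\}$, and its coefficient is non-zero. Hence $H_{g,i}/H_{1,i}\to g(\omega_{n_1})\cdots g(\omega_{n_i})$ as $\varepsilon\to0$, and so
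$$\frac{H_{g,j}\,H_{1,j-1}}{H_{g,j-1}\,H_{1,j}}\longrightarrow g(\omega_{n_j})=g(z_s).$$
Fix $\varepsilon$ so small that, on every input, the denominators are non-zero and substituting these fractions for $\lambda(z_s)$ preserves the sign of $F$. The fractions have the common denominator $Q=H_{1,j}\prod_g H_{g,j-1}$, where $g$ ranges over the coordinates of $\lambda$. Both $Q$ and the corresponding numerators have degree at most $(d+1)t$. Multiplying by $Q^{2\delta}>0$ gives the new polynomial.

In each case the dimension grows by a factor of at most $8t$, and the degree by a factor of at most $5td$. The bounds follow after at most $\ell$ stages. ∎

We describe programs informally from now on. Branching is implemented by evaluating both branches and making a choice, and loops with a bounded number of iterations are unrolled. Equality is tested by taking the first difference of two singletons.

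The following operations on the nodes $A,B$ of a fixed tree also take $O(1)$ instructions of range $1$:

- finding their lowest common ancestor;
- testing whether $A$ is an ancestor of $B$;
- finding the child of $A$ towards $B$, when $A$ is a proper ancestor of $B$.

Indeed, order the nodes by level. If $A\ne B$, the first difference of their sets of ancestors is a child of their lowest common ancestor.

### 3.2 Searching in subtrees of bounded width

Both main theorems reduce to the following situation.

**Definition 3.** Let $T$ be a tree with all leaves on level $h+2$. A *$K$-system* assigns to each leaf $x$ a subtree $\partial(x)$, contained in levels $0,\dots,h$, so that:

- **(S1)** $\partial(x)$ has at most $K$ nodes on each level.
- **(S2)** Suppose that $x_{i+1}=x'_{i+1}$, and that $B$ is a node of level at most $i$ with no descendant on level $i$ in $\partial(x)\cup\partial(x')$. Then $B\in\partial(x)$ if and only if $B\in\partial(x')$.

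Fix a $K$-system and a linear order on the nodes in which smaller levels come first. For $B\in\partial(x)$, the *end* of $B$ is its last descendant in $\partial(x)$. The nodes with a given end form a vertical path, which we call a *strand* of $x$. The strands partition $\partial(x)$.

*Every path from the root to a node meets at most $K$ strands of $x$.* To see this, let $B$ be the deepest node of $\partial(x)$ on the path. A strand that meets the path contains an ancestor of $B$, and its end is not earlier than $B$ in the order. So it has a node on the level of $B$, and (S1) applies.

If a strand $Q$ of $x$ ends on level $s$, its *record* is the pair $(Q,x_{s+2})$.

**Lemma 4.** *There is a program of length $O(K^2)$ and range $8K^2$ that, given a leaf $x$, a node $B$ on some level $i\le h+1$, and the node $x_{i+1}$, decides whether $B\in\partial(x)$. If so, it returns the record of the strand containing $B$.*

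*Proof.* Let $I(x)$ be the set of records of $x$. For each node $A$ on level $i+1$, fix a leaf $x'$ below it, and let $J(A)$ be the set of records of those strands of $x'$ that end on a level smaller than $i$. Order records by the level on which their strands start. Take $A=x_{i+1}$.

The set $I(x)\triangle J(A)$ contains the record of every strand of $x$ that meets level $i$. We claim that it contains at most $8K^2$ records of strands starting on level at most $i$. For the proof, consider only such strands.

Let $W$ be the set of ancestors of the nodes of $\partial(x)\cup\partial(x')$ on level $i$. Call a strand of $x$ or $x'$ *special* if it meets $W$. As $W$ is a union of at most $2K$ paths from the root, there are at most $4K^2$ special strands.

Let $Q$ be a strand of $x$ that is not special, and let $C$ be its top node. Then $Q$ ends on a level $s<i$. By (S2), the subtrees $\partial(x)$ and $\partial(x')$ contain the same descendants of $C$. So $Q$ is contained in a strand $Q'$ of $x'$ with the same end. If $Q'$ is not special either, then $Q=Q'$ by symmetry. Since $x_{s+2}=x'_{s+2}$, the record of $Q$ then belongs to both $I(x)$ and $J(A)$. The same argument applies with $x$ and $x'$ exchanged.

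Thus each record being counted belongs to a special strand, or to a strand that shares its end with a special strand of the other leaf. This proves the claim.

The program computes the first $8K^2$ elements of $I(x)\triangle J(A)$. For each of them, two ancestor tests decide whether its strand contains $B$. No strand recorded in $J(A)$ does, so the answer is correct. ∎

**Lemma 5.** *For leaves $x,y$, let $m$ be the largest level such that $y_m\in\partial(x)$ and $x_m\in\partial(y)$. There is a program of length $O(K^3)$ and range $8K^2$ that, given $x$ and $y$, computes:*

1. *the nodes $x_{m+1}$ and $y_{m+1}$, and whether $y_{m+1}\in\partial(x)$;*
2. *the pairs $(x_{m+2},y_m)$ and $(y_{m+2},x_m)$, each as a single value.*

*Proof.* The program works in rounds. A round starts with the nodes $x_i$ and $y_i$ for some $i\le m$. Initially $i=0$.

Compute $x_{i+1}$ and $y_{i+1}$ by taking children towards $x$ and $y$. By Lemma 4, find the record $(Q,x_{s+2})$ of the strand of $x$ containing $y_i$, and the record $(Q',y_{s'+2})$ of the strand of $y$ containing $x_i$. Let $C$ and $C'$ be the ends of $Q$ and $Q'$. Lookups in the two records give the nodes $(x_s,C)$ and $(C',y_{s'})$ of the square of $T$.

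Compute their lowest common ancestor. It equals $(x_j,y_j)$, where $j$ is the largest level such that $y_j\in Q$ and $x_j\in Q'$. In particular $i\le j\le m$. Compute the next two ancestors of $x$ and of $y$, and use Lemma 4 to test whether $y_{j+1}\in\partial(x)$ and $x_{j+1}\in\partial(y)$.

If both tests succeed, start a new round with $i=j+1$. By the maximality of $j$, at least one of the two strands changes. The path from the root to $y$ meets at most $K$ strands of $x$, and symmetrically. So there are at most $2K$ rounds.

Otherwise $j=m$, and the first item is known. For the second, let $C^+$ be a fixed descendant of $C$ on level $s+2$. A lookup in the record of $Q$ gives the node $(x_{s+2},C^+)$ of the square, which lies at least two levels below $(x_m,y_m)$. Descend two levels from $(x_m,y_m)$ towards it. The result is a pair $(x_{m+2},B)$ in which $B$ is a grandchild of $y_m$, so one more lookup gives $(x_{m+2},y_m)$. The other pair is obtained symmetrically. ∎

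## 4 Sign-rank of graphs of linear neighborhood complexity

In this section we prove the main result.

**Theorem 6.** *Every graph of neighborhood complexity at most $c$ has sign-rank at most $2^{2^{O(c^3\log c)}}$.*

The hypothesis is used only in the following lemma. When one partition refines another, the *children* of a coarse part are the fine parts contained in it.

**Lemma 7.** *Let $G=(V,E)$ have neighborhood complexity at most $c$, and put $K=2c$ and $L=32c^2$. There are sets $\emptyset=S_0\subseteq S_1\subseteq\dots\subseteq S_h=V$ such that the partitions $\mathcal P_i=\mathcal P(S_i)$ satisfy:*

- **(H1)** *Every vertex crosses at most $K$ parts of $\mathcal P_i$.*
- **(H2)** *For $i<h$, the set $S_{i+1}$ meets every part of $\mathcal P_i$.*
- **(H3)** *For $i<h$, $B\in\mathcal P_i$ and $u\in V$, either fewer than $L$ children of $B$ in $\mathcal P_{i+1}$ are contained in $N(u)$, or fewer than $L$ are disjoint from $N(u)$.*

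*Proof.* Choose $h\ge2$ with $(8c)^h>|V|$. Start with $S_h=V$ and all other sets empty. To *insert $u$ on level $i$* means to add it to every $S_j$ with $j\ge i$. For $1\le i<h$, apply the following rules as long as possible, always using the current partitions.

- (a) If $u$ crosses more than $K$ parts of $\mathcal P_i$, insert $u$ on level $i$.
- (b) If a part of $\mathcal P_{i-1}$ is disjoint from $S_i$, insert one of its vertices on level $i$.
- (c) If $u$ and some $B\in\mathcal P_i$ violate (H3), insert $u$ on level $i$.

Each application enlarges $S_i$, so the process stops. All the required conditions then hold, except possibly (H3) for $i=0$. To prove this last condition we show that $\mathcal P_1$ has fewer than $L$ parts.

Let $s_i$ and $p_i$ be the final sizes of $S_i$ and $\mathcal P_i$. Rule (b) makes $S_1$ non-empty, so $p_i\le cs_i$ for $i\ge1$. We count the applications of each rule on a level $1\le i<h$.

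Rule (a) creates more than $2c$ new parts of $\mathcal P_i$ each time. So it is applied at most $p_i/(2c)\le s_i/2$ times.

The vertices inserted by rule (b) lie in pairwise different parts of the final $\mathcal P_{i-1}$. So it is applied at most $p_{i-1}$ times.

For rule (c), let $w(B)$ be the number of parts of the final $\mathcal P_{i+1}$ contained in $B$. Consider the potential
$$\sum_{B\in\mathcal P_i}\max\{w(B)/L-1,\,0\},$$
summed over the current partition. It starts at no more than $p_{i+1}/L$ and never increases when a part is split. Rule (c) splits a part into two pieces with $w\ge L$, which lowers the potential by $1$. So this rule is applied at most $p_{i+1}/L$ times.

Every vertex of $S_i\setminus S_{i-1}$ was inserted on level $i$. Therefore
$$s_i\le s_{i-1}+\frac{s_i}2+p_{i-1}+\frac{p_{i+1}}L .$$
Writing $s^*_i=\max\{s_i,1\}$, we obtain
$$s_i\le 4c\,s^*_{i-1}+\frac{s_{i+1}}{16c}.$$
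Hence $s_i\ge8c\,s^*_{i-1}$ implies $s_{i+1}\ge8c\,s_i$. If $s_1\ge8c$, induction gives $s_h\ge(8c)^h>|V|$, which is impossible. So $s_1<8c$ and $p_1<8c^2<L$. ∎

*Proof of Theorem 6.* Take the sets from Lemma 7 and put $S_{h+1}=S_{h+2}=V$. Conditions (H1)–(H3) remain true on the added levels. Let $T$ be the tree whose nodes on level $i$ are the parts of $\mathcal P_i$, ordered by inclusion. Write $u_i$ for the node on level $i$ that contains the vertex $u$.

Let $\partial(u)$ consist of the root and all nodes crossed by $u$. This is a subtree within levels $0,\dots,h$. It depends only on $N(u)$, that is, on the leaf containing $u$. We check that it defines a $K$-system.

Condition (S1) is (H1). For (S2), suppose that $u_{i+1}=u'_{i+1}$ and that neither $u$ nor $u'$ crosses any descendant of $B$ on level $i$. By (H2), each of these descendants contains a vertex of $S_{i+1}$, and $u$ and $u'$ have the same adjacency to that vertex. So $N(u)\cap B=N(u')\cap B$, which gives (S2).

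We now give a program that decides whether $u$ and $v$ are adjacent. Look up their leaves and run the program of Lemma 5. By the maximality of $m$, either $v_{m+1}\notin\partial(u)$ or $u_{m+1}\notin\partial(v)$, and the program knows which case to use. By symmetry assume the former, so $u$ does not cross $v_{m+1}$.

For each node $B$ on a level $i\le h+1$, fix a vertex $\operatorname{rep}(B)\in B\cap S_{i+1}$. For each leaf fix any of its vertices as $\operatorname{rep}$. Put $u'=\operatorname{rep}(u_{m+2})$. As $u$ and $u'$ have the same neighbors in $S_{m+2}$,
$$v\in N(u)\iff \operatorname{rep}(v_{m+1})\in N(u)\iff \operatorname{rep}(v_{m+1})\in N(u').$$

By (H1) and (H3) applied to $u'$, the truth value of $\operatorname{rep}(B)\in N(u')$ is the same for all but at most $K+L$ children $B$ of $v_m$. This default value and the list of exceptions depend only on the pair $(u_{m+2},v_m)$, which we hold as a single value. We look them up and compare $v_{m+1}$ with each exception. This decides adjacency.

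The program has length $\ell=O(c^3)$ and range $t=O(c^2)$. Lemma 2 gives a polynomial $F(p(u),p(v))$ of degree $\delta\le(8t)^{\ell^2}$ with labels in dimension $d\le(8t)^\ell$. Grouping its terms by the monomials in $p(u)$ writes it as an inner product $\langle a_u,b_v\rangle$ in dimension at most $(\delta+1)^d=2^{2^{O(c^3\log c)}}$. ∎

The following classes have linear neighborhood complexity by [5, 17], by [3, Theorems 1.5 and 1.6], and by [19, Theorem 1].

**Corollary 8.** *Classes of bounded twin-width, of bounded radius-2 merge-width or of bounded radius-2 flip-width have bounded sign-rank. So do all small hereditary classes.*

## 5 First-order formulas in classes of bounded merge-width

We now turn to relations of arbitrary arity.

**Theorem 9.** *Let $\mathcal C$ be a class of bounded merge-width and let $\varphi(x_1,\dots,x_k)$ be a first-order formula. There is $D$ such that every $G\in\mathcal C$ admits a map $p:V(G)\to\mathbb R^D$ and a polynomial $F$ of degree at most $D$ with the following property: $F(p(v_1),\dots,p(v_k))$ is positive if $G\models\varphi(v_1,\dots,v_k)$, and negative otherwise.*

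The *$q$-type* of a tuple is the set of formulas of quantifier rank at most $q$ that it satisfies. We need a standard form of Gaifman locality [13]. Since its constants must not depend on the number of unary predicates, we include a proof in Appendix A.

**Lemma 10.** *For all $q,k$ there are $r_0,q'$ such that the following hold in every finite structure with two symmetric binary relations and any number of unary predicates. Distances are measured in the union of the two relations.*

1. *Split two $k$-tuples along the same partition of their indices. Suppose that, within each tuple, different subtuples are at distance greater than $r_0$, and that corresponding subtuples have the same $q'$-type. Then the two tuples have the same $q$-type.*
2. *If at most $w$ of the unary predicates meet the $r_0$-neighborhood of a set $X$, then the number of $q$-types of tuples in $X^k$ is bounded in terms of $q,k,w$.*

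### 5.1 Types along a construction sequence

Fix a construction sequence of $G$ and number its states backwards, from the initial state $h$ to the final state $1$. *Step $i$* leads from state $i+1$ to state $i$.

Let $\mathbb A_i$ be the structure on $V$ with a relation for the resolved edges of state $i$, a relation for its resolved non-edges, and a unary predicate for each of its parts. Let $\operatorname{dist}_i$ be the distance in $\mathbb A_i$. Distances can only decrease as $i$ decreases.

The structure $\mathbb A_i$ is definable in $\mathbb A_{i+1}$ without quantifiers. So the $q$-type of a tuple in $\mathbb A_{i+1}$ determines its $q$-type in $\mathbb A_i$. The $q$-types of $k$-tuples therefore form a tree $T_{k,q}$, whose nodes on level $i\ge1$ are the types realized in $\mathbb A_i$. We add a root on level $0$.

Only finitely many radii occur in the argument below, and they depend only on $\varphi$. We choose the sequence so that its width at the largest of them is bounded by a constant depending on $\mathcal C$ and $\varphi$. From now on, *bounded* means bounded in terms of $\mathcal C$ and $\varphi$.

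For fixed $k,q,s$, the second part of Lemma 10 gives two facts.

- **(B1)** In $\mathbb A_i$, the $k$-tuples with all entries within distance $s$ of a given vertex have a bounded number of $q$-types.
- **(B2)** Suppose that step $i$ resolves $A$ and $B$. In $\mathbb A_{i+1}$, the $k$-tuples with all entries within distance $s$ of $A\cup B$ have a bounded number of $q$-types.

For (B2), note that step $i$ does not change the partition, and that $A\cup B$ has diameter at most $2$ in $\mathbb A_i$. So the $(s+r_0)$-neighborhood of $A\cup B$ in $\mathbb A_{i+1}$ lies in a ball of radius $s+r_0+2$ in $\mathbb A_i$.

Fix a radius $r\ge1$. A vertex $u$ is *active at step $i$* if this step resolves parts $A,B$ and $\operatorname{dist}_{i+1}(u,A\cup B)\le r$. For $u\ne v$, let $\mu(u,v)$ be the largest $i$ such that both are active at step $i$. It exists because the pair $uv$ is resolved at some step. We have
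$$\operatorname{dist}_j(u,v)\le r\ \Longrightarrow\ \mu(u,v)\ge j\ \Longrightarrow\ \operatorname{dist}_j(u,v)\le2r+2.\tag{1}$$
For the first implication, consider the step at which the distance first becomes at most $r$. A shortest path uses a pair resolved at this step, so both vertices are active there. The second implication follows from the bound on the diameter of $A\cup B$.

**Lemma 11.** *For each fixed $r$, a program of bounded length and range computes $\mu(u,v)$ from $u\neq v$.*

*Proof.* Take the tree $T_{1,r}$. Its nodes on level $h$ correspond to single vertices. Extend it by two levels in which each node has one child.

Whether $u$ is active at step $j-1$ is determined by its node $u_j$. Call this node *active* if it is. By (B2), each level has a bounded number of active nodes. Let $\partial(u)$ consist of the root and the ancestors of all active nodes on those levels $j$ for which $u_j$ is active.

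A node of $\partial(u)$ on level $i\ge1$ is either active or an ancestor of an active node on a level $j>i$ with $u_j$ active. In the latter case it is the type of a vertex $v$ with $\operatorname{dist}_i(u,v)\le2r+2$. So (B1) and (B2) give (S1) with a bounded $K$.

For (S2), let $u_{i+1}=u'_{i+1}$, and let $B\in\partial(u)$ have level at most $i$ and no descendant on level $i$ in $\partial(u)$. Then $B$ is the root, or it is an ancestor of an active node on a level $j<i$ with $u_j$ active. As $u_j=u'_j$, we get $B\in\partial(u')$.

Apply Lemma 5. If $u_j$ and $v_j$ are both active, then $v_j\in\partial(u)$ and $u_j\in\partial(v)$, so $j\le m$. The largest such $j$, which equals $\mu(u,v)+1$, can therefore be looked up from the pair $(u_{m+2},v_m)$. ∎

### 5.2 Proof of Theorem 9

Call a tuple *$s$-tight in state $j$* if its entries are pairwise within distance $s$ in $\mathbb A_j$.

**Lemma 12.** *For fixed $k,q,s$, there is a program of bounded length and range that, given $\bar v\in V^k$, returns a node of $T_{k,q}$ representing the type of $\bar v$. The level of this node is at least $1$, and at least $j$ for every state $j$ in which $\bar v$ is $s$-tight.*

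*Proof.* We use induction on $k$. If all entries are equal, look up the type on level $h$ from $v_1$. This covers $k=1$.

Otherwise, take $r_0,q'$ from Lemma 10, and define $\mu$ with $r=\max\{r_0,s,1\}$. For $1\le j\le h$, let $\Gamma_j$ be the graph on $\{1,\dots,k\}$ in which $a$ and $b$ are adjacent if $v_a=v_b$ or $\mu(v_a,v_b)\ge j$. Then $\Gamma_1$ is complete and $\Gamma_h$ is disconnected. Let $i$ be the largest index for which $\Gamma_i$ is connected. By (1), if $\bar v$ is $s$-tight in state $j$, then $j\le i$. So it suffices to return the type of $\bar v$ on level $i+1$.

Compute all the numbers $\mu(v_a,v_b)$ by Lemma 11, and compare them by ancestor tests in a path. One of these numbers is $i$. The comparisons identify it, and they also identify the components of $\Gamma_{i+1}$. These components split $\bar v$ into at least two shorter subtuples. We branch over the boundedly many possible splits.

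By (1), in state $i+1$ different subtuples are at distance greater than $r$, and each subtuple is $s'$-tight for $s'=k(2r+2)$. Each subtuple also contains a vertex active at step $i$, since its component is joined to another one in $\Gamma_i$. Thus all its entries lie within distance $r+s'$, in $\mathbb A_{i+1}$, of the parts resolved at step $i$. By (B2), its $q'$-type on level $i+1$ belongs to a list of bounded length that depends only on $i$ and on the length of the subtuple.

For each subtuple, run the program given by the induction hypothesis for $q'$ and $s'$. It returns a node on level at least $i+1$. Look up the list from $i$, and use ancestor tests to find the position in the list of that node's ancestor on level $i+1$.

By the first part of Lemma 10, the number $i$, the split and these positions determine the $q$-type of $\bar v$ in $\mathbb A_{i+1}$. There are boundedly many possibilities for the split and the positions. For each of them, the answer is a lookup from $i$. ∎

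*Proof of Theorem 9.* Apply Lemma 12 with $s=1$ and with $q$ equal to the quantifier rank of $\varphi$. The returned node determines the $q$-type of $\bar v$ in $\mathbb A_1$. All edges of $G$ are resolved in that state, so this type determines whether $G\models\varphi(\bar v)$. Lemma 2 completes the proof. ∎

## 6 Distal combinatorial tools

We use three known facts about the real field.

- Every semialgebraic relation is distal in $(\mathbb R,+,\cdot,<)$, for parameter sets of size at least two [8].
- For $n$ hyperplanes in $\mathbb R^D$ and $1\le r\le n$, the space is covered by $O_D(r^D)$ closed, possibly unbounded, full-dimensional simplices, each with interior meeting at most $n/r$ of the hyperplanes [6].
- For every semialgebraic $\theta\subseteq(\mathbb R^D)^k$ there is $C$ with the following property. For each $0<\varepsilon<1$ and each finitely supported probability measure on $\mathbb R^D$, there is a partition of $\mathbb R^D$ into at most $C\varepsilon^{-C}$ parts such that the products of $k$ parts on which $\theta$ is not constant have total product measure at most $\varepsilon$ [9, Theorem 5.8].

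**Theorem 13.** *Let $\mathcal C$ have linear neighborhood complexity and let $\varphi(x;y)\equiv E(x,y)$. Alternatively, let $\mathcal C$ have bounded merge-width and let $\varphi(\bar x;\bar y)$ be any first-order formula. Let $k$ be the number of free variables of $\varphi$. There is a constant $C$ such that the following hold.*

1. *(Distality.) The graphs of $\mathcal C$ have expansions to a common finite signature such that $\varphi$ is distal in the expanded class.*
2. *(Cutting lemma.) For $G\in\mathcal C$, a set $A$ of $n$ parameter tuples and $1\le r\le n$, the $\bar x$-tuples can be partitioned into at most $Cr^C$ sets. On each of these sets, $\varphi(\bar x;\bar a)$ is constant for all but at most $n/r$ tuples $\bar a\in A$.*
3. *(Regularity lemma.) For $G\in\mathcal C$ and $0<\varepsilon<1$, there is a partition of $V(G)$ into at most $C\varepsilon^{-C}$ parts $V_i$ such that the boxes $V_{i_1}\times\dots\times V_{i_k}$ on which $\varphi$ is not constant contain at most $\varepsilon|V(G)|^k$ tuples in total.*

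*Proof.* Take the labels and the polynomial from Theorem 6 or Theorem 9, and append the coefficients of the polynomial to every label. Then $\varphi$ is the preimage, under the labeling $p$, of one semialgebraic relation $\theta$ that does not depend on $G$.

For the first item, take the formulas witnessing that $\theta$ is distal, and add their preimages under $p$ as new relations. The preimages of the cells form the required cover. If all parameter tuples have the same image, use $\varphi$ and $\neg\varphi$ instead.

For the second item, expand the polynomial as an inner product $\langle a_{\bar x},b_{\bar y}\rangle$ in bounded dimension. All signs are strict, so we may perturb the vectors $b_{\bar y}$ to make their orthogonal hyperplanes distinct. Take the simplices for the hyperplanes corresponding to $A$. Perturb each $a_{\bar x}$ into the interior of a simplex, and group the tuples accordingly.

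For the third item, apply the regularity lemma for $\theta$ to the image under $p$ of the uniform measure on $V(G)$, and take the preimages of the parts. ∎

Finally, we show that linear growth is the exact threshold, by a standard argument with expanders.

**Proposition 14.** *Let $f:\mathbb N\to[2,\infty)$ be non-decreasing and unbounded. Consider the class of graphs that have at most $f(|A|)\,|A|$ neighborhoods in every non-empty set $A$. This class does not satisfy the third item of Theorem 13 for the edge relation. In particular, it has unbounded sign-rank.*

*Proof.* For each prime $p\equiv1\pmod4$, there are $(p+1)$-regular graphs of arbitrarily large girth $g$ in which all eigenvalues but the largest have absolute value at most $2\sqrt p$ [16]. Choose one with $f(\lceil g/2\rceil)\ge p+2$.

If $|A|\ge g/2$, there are at most $(p+1)|A|+1\le f(|A|)|A|$ neighborhoods in $A$. If $|A|<g/2$, the incidence graph between $A$ and its distinct neighborhoods of size at least two is a forest. Indeed, a cycle in it would give a cycle of length at most $2|A|$ in the graph. So there are at most $|A|-1$ such neighborhoods, and at most $2|A|$ neighborhoods in total. The graph therefore belongs to the class.

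Let $n$ be its number of vertices. By the expander mixing lemma, two sets $X,Y$ with no edges between them satisfy $|X||Y|\le4n^2/p$. Two non-empty sets with all edges between them satisfy $|X||Y|\le(p+1)^2$. On the other hand, the third item with $\varepsilon=1/2$ would give a pair of one of these two kinds with $|X||Y|\ge\gamma n^2$, for a fixed $\gamma>0$. This is impossible when $p$ and $g$ are large.

The last assertion follows because the proof of Theorem 13 for the edge relation uses only bounded sign-rank. ∎

## 7 Conclusions

The cutting lemma and the regularity lemma for bounded twin-width are consequences of neighborhood complexity alone. The same geometric explanation covers all first-order formulas on classes of bounded merge-width.

This generality has a cost. Our constants are much larger than those obtained in [17] for twin-width, and we do not know whether the sign-rank can be bounded by a polynomial in $c$. Also, the expansion in Theorem 13 is more complicated than a linear order, and we do not claim that formulas using the new relations are distal.

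Applied to incidence graphs, Theorem 6 says that a set system has bounded sign-rank when both its shatter function and its dual shatter function are linear. Lemma 5 uses both bounds, since it follows the strands of the two vertices at once. We leave open whether one of the two bounds is enough.

## Appendix A. Proof of Lemma 10

Write $\bar u\sim_{r,p}\bar v$ if $\bar u$ and $\bar v$ have the same $p$-type in the substructures induced by their respective $r$-neighborhoods. We show that for all $q,k$ there are $r,p$, independent of the signature, such that $\sim_{r,p}$ implies equality of $q$-types for $k$-tuples of one structure. We use two standard facts: disjoint unions preserve equality of $p$-types, and relativizing a formula to an $r$-neighborhood adds at most $r$ to its quantifier rank.

For $q=0$ take $r=p=0$. Suppose that $r,p$ work for $q-1$ and $k+1$. Let $\bar u\sim_{7r+3,P}\bar v$, where $P$ is large in terms of $r,p,k$. By symmetry, it suffices to find, for each vertex $a$, a vertex $b$ with $\bar ua\sim_{r,p}\bar vb$.

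If $\operatorname{dist}(a,\bar u)\le6r+3$, the $r$-neighborhood of $a$ lies in the $(7r+3)$-neighborhood of $\bar u$. The assumed equivalence then provides $b$.

Otherwise, let $\tau$ be the $\sim_{r,p}$-class of $a$. Any $b\in\tau$ with $\operatorname{dist}(b,\bar v)>2r+1$ works, by taking disjoint unions. Suppose that there is no such $b$. Let $Y\subseteq\tau$ be a largest set with pairwise distances greater than $4r+2$. All of $Y$ lies within distance $2r+1$ of $\bar v$, so $|Y|\le k$.

The existence of such a set near $\bar v$ is expressible in the $(7r+3)$-neighborhood of $\bar v$, with quantifier rank bounded in terms of $r,p,k$. So there is a set of the same size, with the same properties, within distance $2r+1$ of $\bar u$. Adding $a$ to it contradicts the maximality of $|Y|$. This completes the induction.

Now put $r_0=2r+1$ and $q'=p+r$. Under the assumptions of the first part of the lemma, the $r$-neighborhood of each tuple is the disjoint union of the $r$-neighborhoods of its subtuples, and corresponding subtuples are $\sim_{r,p}$-equivalent. So the two tuples are $\sim_{r,p}$-equivalent and have the same $q$-type.

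In the second part, the $r$-neighborhoods of all tuples in $X^k$ are structures over one signature with at most $w$ unary predicates. The number of $p$-types of $k$-tuples over this signature is bounded in terms of $p,k,w$. ∎
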